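# Square-lattice self-avoiding walks number at most $\exp(n^{o(1)})\,\mu^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_n$ be the number of $n$-step self-avoiding walks from the origin of $\mathbb Z^2$, and let $\mu$ be the connective constant. We prove that $\log(c_n/\mu^n)\le \exp(C\sqrt{\log n\log\log n})=n^{o(1)}$ for all $n\ge3$. The best previous bound was $o(n^{1/3})$. We deduce lower bounds of the same quality for the numbers of bridges and polygons.

## 1. Introduction

Submultiplicativity gives $c_n\ge\mu^n$, and it is predicted that $c_n=n^{11/32+o(1)}\mu^n$ [Ni]. The following upper bounds on $\log(c_n/\mu^n)$ were known for $\mathbb Z^2$.

- Hammersley and Welsh [HW] proved the bound $O(n^{1/2})$.
- Hutchcroft [Hu] proved $o(n^{1/2})$, using the sub-ballisticity theorem of [DH]. This was made quantitative in [APPP].
- Duminil-Copin, Ganguly, Hammond and Manolescu [DGHM, Theorem 1.2] proved $n^{1/2-\varepsilon}$ for every $\varepsilon<1/466$, on a set of lengths of upper density one.
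- Lu [Lu] recently proved $o(n^{1/3})$ for all lengths. To our knowledge this is the best previous result.

More is known on the honeycomb lattice, through exact identities that are not available on $\mathbb Z^2$. There the preprint [OA] gives a polynomial bound on $c_n/\mu^n$, improving on [DGHM, Theorem 1.3].

We show that on $\mathbb Z^2$ the exponent $1/3$ can be replaced by any positive number.

**Theorem 1.** *There is a constant $C$ such that, with*
$$\Psi(n)=\exp\big(C\sqrt{\log n\,\log\log n}\big),$$
*we have $c_n\le e^{\Psi(n)}\mu^n$ for all $n\ge3$. In particular, for every $\varepsilon>0$ and all large $n$,*
$$c_n\le \exp(n^\varepsilon)\,\mu^n .$$
*More strongly, give weight $\mu^{-j}$ to each $j$-step walk. Then the self-avoiding walks from the origin of vertical extent at most $n$, of all lengths, have total weight at most $e^{\Psi(n)}$.*

Let $b_n$ be the number of $n$-step bridges, and $p_n$ the number of $n$-step self-avoiding polygons up to translation. Both are at most $\mu^n$. The classical lower bounds valid at every length (every even length, for polygons) have the form $e^{-C\sqrt n}\mu^n$ [MS, Chapter 3].

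**Theorem 2.** *After increasing $C$, we have $b_n\ge e^{-\Psi(n)}\mu^n$ for all $n\ge3$, and $p_n\ge e^{-\Psi(n)}\mu^n$ for all even $n\ge4$.*

The only non-elementary input to Theorem 1 is Kesten's relation, stated in (2.1). We do not obtain the conjectured polynomial bound.

**Method.** The Hammersley–Welsh decomposition cuts a walk into bridges. At each turning point, two bridges leave adjacent sites and avoid each other, forming a *hairpin*. Following Lu [Lu], we compare the two legs with independent infinite bridges, group the branches by height, and gain a factorial from the ordering of their heights.

Lu uses the order of the two legs at their common renewal levels. We use the full avoidance constraint. Our main estimate says that the expected number of renewals of one leg below height $n$, before it collides with the other leg, is $n^{o(1)}$.

The reason is as follows. If hairpins were more abundant, we could glue hairpins to upside-down hairpins and produce more irreducible bridges than Kesten's relation allows. The glued shapes are zigzags, which also play a central role in [DH]. The difficulty is to glue without any separation or crossing estimates. We do this with a second-moment inequality for words (Lemma 8) and a stability lemma (Lemma 10).

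Section 2 collects renewal estimates. Section 3 reduces the theorems to a recursive inequality, Proposition 5, which is proved in Sections 4 and 5. The letter $C$ denotes absolute constants.

## 2. Bridges and renewal estimates

We shift the lattice to $\mathbb Z\times(\mathbb Z+\frac12)$. For an integer $r$, *level $r$* is the horizontal line at height $r$. *Row $r$* is the set of vertices between levels $r-1$ and $r$.

A *bridge* $b$ of height $h(b)=h\ge1$ is a self-avoiding path that starts at $(0,\frac12)$, stays in rows $1,\dots,h$ and ends in row $h$. We add a vertical half-edge at each end, so that $b$ is a simple curve from its *root* $(0,0)$ to level $h$. Its weight is $w(b)=\mu^{-|b|}$, where $|b|$ is its number of vertices. Bridges with $n$ vertices correspond bijectively to the usual $n$-step bridges. We also allow the empty bridge, of height $0$ and weight $1$. The weight of a tuple is the product of the weights, and the weight of a set is the sum.

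Write $ab$ for the concatenation of two bridges. If $b=ac$, then $a$ is a *prefix* of $b$. We write $a\le b$, and $a<b$ if also $a\neq b$. **A prefix is always a bridge.** The heights of the prefixes of $b$ form the set $\mathcal R(b)$ of *renewal levels*. These are $0$, $h(b)$, and the levels that $b$ crosses exactly once.

Let $\bar b$ be the reflection of $b$ in the vertical axis. Let $b^*$ be the bridge obtained by rotating $b$ through $\pi$, reversing time and translating. Both involutions preserve height and weight, and $(ab)^*=b^*a^*$.

A nonempty bridge is *irreducible* if it is not a concatenation of two nonempty bridges. Every bridge factors uniquely into irreducible *pieces*. Kesten's relation [Ke] (see also [MS, Section 4.2]) states that
$$\sum_{\xi\text{ irreducible}}w(\xi)=1. \tag{2.1}$$

Let $H$ be the height of a piece with law $w$. Throughout, $\alpha$ and $\beta$ are independent infinite concatenations of i.i.d. pieces with this law. Thus $\mathbb P(a\le\alpha)=w(a)$, and given $a\le \alpha$ the rest of $\alpha$ is a fresh copy of $\alpha$. Put
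$$\rho_g=\mathbb P(g\in\mathcal R(\alpha)),\qquad N(y)=\sum_{g=0}^y\rho_g,\qquad \ell(y)=1+\log(y+1).$$
So $N(y)$ is the weight of the set of bridges of height at most $y$, and $1\le N(y)\le y+1$.

**Lemma 3.** *Let $y,y'\ge1$ be integers.*

(a) *$N(y+y')\le N(y)+N(y')$ and $\mathbb E\big[|\mathcal R(\alpha)\cap[0,y]|^2\big]\le2N(y)^2$.*

(b) *$\mathbb P(H>y)\le1/N(y)$ and $\sum_{g=0}^y\rho_g\,\mathbb P(H>g)\le\ell(y)$.*

(c) *$\mathbb E\min(H,y)\le2y/N(y)$.*

(d) *If a set $V$ of bridges is closed under taking prefixes, then*
$$\mathbb P(\text{every prefix of $\alpha$ of height at most $y$ lies in }V)\le 2w(V)/N(y).$$

*Proof.* (a) For the first inequality, restart $\alpha$ at its first renewal level above $y$. The second follows from $\mathbb P(g,\,g+g'\in\mathcal R(\alpha))=\rho_g\rho_{g'}$.

(b) Decomposing according to the last renewal level in $[0,y]$ gives
$$1=\sum_{g=0}^y\rho_g\mathbb P(H>y-g)\ge N(y)\,\mathbb P(H>y).$$
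Hence the sum in (b) is at most $\sum_{g=0}^y\rho_g/N(g)\le1+\log N(y)$.

(c), (d) Let $\tau$ be the number of prefixes of $\alpha$ that lie in $V$ and have height at most $y$. Let $H_1,H_2,\dots$ be the heights of the pieces, and put $S=\sum_{i\le\tau}\min(H_i,y)$. The event $\{\tau\ge i\}$ depends only on the first $i-1$ pieces. Therefore $\mathbb ES=\mathbb E\tau\cdot\mathbb E\min(H,y)$.

If $V$ is the set of all bridges, then $\mathbb E\tau=N(y)$ and $S\le2y$. This gives (c). In general $\mathbb E\tau\le w(V)$, and $S\ge y$ on the event in (d). Markov's inequality and (c) give (d). ∎

Let $\mathcal F_r$ be the $\sigma$-field generated by the shortest prefixes of $\alpha$ and $\beta$ of height at least $r$. Given $\mathcal F_r$, the remaining pieces are i.i.d. with law $w$. A random set $\mathcal S$ of levels is *adapted* if $\{r\in\mathcal S\}\in\mathcal F_r$ for each $r$. Write $\alpha^-(r)$ for the largest renewal level of $\alpha$ in $[0,r]$, and define $\beta^-(r)$ likewise.

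**Lemma 4.** *If $\mathcal S\subseteq\mathcal R(\alpha)$ is adapted and $y\ge1$, then*
$$\mathbb E\,\#\{r\in\mathcal R(\beta): r\le y,\ \alpha^-(r)\in\mathcal S\}\le\ell(y)\,\mathbb E|\mathcal S|.$$
*The same holds with $\alpha$ and $\beta$ exchanged.*

*Proof.* Condition on $\mathcal F_s$, on the event $s\in\mathcal S$. The piece of $\alpha$ starting at level $s$ has a fresh height $H$. Let $s'$ be the first renewal level of $\beta$ with $s'\ge s$. The level $s'+g$ is a renewal level of $\beta$ with probability $\rho_g$. Moreover, $\alpha^-(s'+g)=s$ requires the independent event $H>g$. So the expected number of counted levels $r$ with $\alpha^-(r)=s$ is at most $\sum_{g=0}^y\rho_g\mathbb P(H>g)\le\ell(y)$. Sum over $s$. ∎

## 3. Hairpins and the reduction to a recursion

### 3.1 Two adjacent bridges

A nonempty bridge divides the open strip that it crosses into a left and a right component. The side on which a vertex lies is determined by the piece occupying that vertex's row. Indeed, the left component of the strip of that piece is connected, avoids the whole bridge, and is unbounded to the left. The same holds on the right. In particular, sides are defined for infinite bridges too.

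Given a pair $(a,b)$ of finite or infinite bridges, **we place the root of $a$ at $(-1,0)$ and the root of $b$ at $(0,0)$.** For $1\le r\le\min(h(a),h(b))$, call row $r$ *ordered* if the following hold:

- every vertex of $a$ in row $r$ is strictly to the left of $b$;
- every vertex of $b$ in row $r$ is strictly to the right of $a$;
- if $r=1$, at least one of $a,b$ has exactly one vertex in that row.

Let $D(a,b)$ be the largest $r\in[0,\min(h(a),h(b))]$, possibly infinite, such that rows $1,\dots,r$ are ordered. Write $D=D(\alpha,\beta)$. Then $\{D\ge r\}\in\mathcal F_r$ and $D(\bar\beta,\bar\alpha)=D$. Define
$$F(L)=\mathbb E\,\big|\mathcal R(\beta)\cap[0,\min(D,L)]\big|=\mathbb E\,\big|\mathcal R(\alpha)\cap[0,\min(D,L)]\big|.$$
The function $F$ is nondecreasing and at least $1$. Our main estimate is the following.

**Proposition 5.** *For all integers $L\ge1$ and $K\ge2$,*
$$F(KL)\le C\,\ell(KL)^6\,\big(F(L)+K^4\big).$$

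Assume the proposition for the rest of this section. For $n\ge3$ put
$$K=\big\lceil\exp\sqrt{\log n\log\log n}\,\big\rceil,\qquad j=\lceil\log n/\log K\rceil .$$
Then $n\le K^j\le n^2$. Let $Q=C\ell(n^2)^6$, where we may assume $C\ge1$. Since $F(1)\le2$, induction gives $F(K^i)\le(2Q)^iK^4$ for $0\le i\le j$. Hence
$$F(n)\le\exp\big(C\sqrt{\log n\log\log n}\big). \tag{3.1}$$

A *hairpin* is a pair $(a,b)$ of finite bridges that are vertex-disjoint when placed as above, and at least one of which has at most one vertex in row $1$. Replacing $a$ and $b$ by prefixes gives another hairpin.

**Lemma 6.** *The hairpins with $h(a),h(b)\le L$ have total weight at most $2\ell(L)N(L)F(L)$.*

*Proof.* By the symmetry $(a,b)\mapsto(\bar b,\bar a)$, we may assume $h(a)\ge h(b)$ at the cost of a factor $2$. The weight of these hairpins is the expected number of them with $a\le\alpha$ and $b\le\beta$.

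For such a hairpin put $r=h(b)$ and $s=\alpha^-(r)$. We claim that $s\le D$, and may assume $s\ge1$. The curve $b$ lies in the strip of $a$, avoids $a$ and starts to its right. So it lies to the right of $a$. In the same way, the prefix of $a$ of height $s$ lies to the left of $b$. The condition on row $1$ holds by the definition of a hairpin. This proves the claim.

Apply Lemma 4 with $\mathcal S=\mathcal R(\alpha)\cap[0,\min(D,L)]$. The expected number of $r\in\mathcal R(\beta)\cap[0,L]$ with $\alpha^-(r)\le D$ is at most $\ell(L)F(L)$. This condition on $r$ is $\mathcal F_r$-measurable. Given $\mathcal F_r$, the expected number of choices of $h(a)\in\mathcal R(\alpha)\cap[r,L]$ is at most $N(L)$. ∎

### 3.2 The branch decomposition

A *half-space walk* $\gamma=(z_1,\dots,z_t)$ is a self-avoiding path, up to translation, whose unique lowest vertex is $z_1$. Put $|\gamma|=t$.

Let $i_0=1$. For odd $r$, let $i_r$ be the last index at which $z_{i_{r-1}},\dots,z_t$ attains its greatest height. For even $r$, use the least height. Stop at the first $k=k(\gamma)\ge1$ with $i_k=t$.

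For $1\le r<k$, the step leaving $z_{i_r}$ is vertical. By extremality and self-avoidance, the step entering $z_{i_r}$ is therefore horizontal. Delete these $k-1$ horizontal edges, and rotate the even-numbered parts through $\pi$. This gives bridges $m_1,\dots,m_k$, the *branches*, with $\sum_r|m_r|=t$. The walk is determined by its branches and the directions of the deleted edges.

The walk never returns to the starting row of a branch. Hence $h(m_1)>\dots>h(m_k)$, and each branch has exactly one vertex in its first row.

Call a pair $(v,u)$ of bridges *linked* if $(v^*,u)$ or $(u,v^*)$ is a hairpin. Each pair $(m_r,m_{r+1})$ is linked. For even $r$, this is seen by reading both parts away from the deleted edge. For odd $r$, first rotate the whole walk through $\pi$.

A *chain* is a sequence of bridges with strictly decreasing heights in which consecutive pairs are linked. Let $Z_k(L)$ be the weight of the chains of $k$ bridges with all heights in $[L,2L)$. We claim that
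$$Z_k(L)\le 4N(2L)\,\frac{\big(16\,\ell(2L)F(2L)\big)^{k-1}}{\lfloor (k-1)/2\rfloor!}\qquad(k\ge1). \tag{3.2}$$

To see this, mark one piece $\xi_i$ in each $m_i$, and write $m_i=u_i\xi_iv_i$. Give the mark a factor $h(\xi_i)/L$. For each $m_i$, these factors sum to at least $1$ over the choices of the mark. Each pair $(v_i,u_{i+1})$ is linked. We now sum independently over the following objects, with all heights at most $2L$.

- The bridges $u_1$ and $v_k$ each have total mass $N(2L)$.
- Each marked piece has total mass at most $4/N(2L)$, by Lemma 3(c).
- Each of the $k-1$ linked pairs has total mass at most $4\ell(2L)N(2L)F(2L)$, by Lemma 6.

Normalise this product measure to a probability measure. The heights $h(u_i\xi_iv_i)$ with $i$ even and $2\le i\le k-1$ are then i.i.d. They are strictly decreasing with probability at most $1/\lfloor(k-1)/2\rfloor!$. This proves (3.2).

Define
$$\mathcal H(n)=\sum_\gamma e^{k(\gamma)}\mu^{-|\gamma|},$$
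where the sum is over half-space walks occupying at most $n$ rows. Grouping the branches by the dyadic range of their heights gives
$$\mathcal H(n)\le\prod_{L\in\{1,2,4,\dots\},\ L\le n}\Big(1+\sum_{k\ge1}(2e)^kZ_k(L)\Big).$$
Since $\sum_{j\ge0}x^j/\lfloor j/2\rfloor!=(1+x)e^{x^2}$, the bounds (3.2) and (3.1) yield, for $n\ge3$,
$$\log\mathcal H(n)\le C(\log n)^3F(2n)^2\le\exp\big(C\sqrt{\log n\log\log n}\big). \tag{3.3}$$

### 3.3 Proofs of the theorems

*Proof of Theorem 1.* Let $z_0,\dots,z_j$ be a self-avoiding walk, and let $z_i$ be its last lowest vertex. Then
$$(z_i,z_{i+1},\dots,z_j)\qquad\text{and}\qquad(z_i-(0,1),\,z_i,z_{i-1},\dots,z_0)$$
are half-space walks with $j+3$ vertices in total. They determine the original walk up to translation. So the walks of vertical extent at most $n$ have total weight at most $\mu^3\mathcal H(n+2)^2$. These include all $n$-step walks. Apply (3.3). ∎

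*Proof of Theorem 2.* By the preceding proof, there are at least $c_{n-3}\ge\mu^{n-3}$ ordered pairs of half-space walks with $n$ vertices in total. Put $k_0=\lceil2\log\mathcal H(n)\rceil+5$. Since $\mu\le3$, the number of these pairs with more than $k_0$ branches in total is at most
$$e^{-k_0}\mathcal H(n)^2\mu^n\le e^{-5}\mu^n\le\tfrac12\mu^{n-3}.$$

For each remaining pair, concatenate all the branches to form a bridge with $n$ vertices. The pair can be recovered from this bridge, the positions of the cuts, and one of three labels at each cut: left step, right step, or change of walk. Hence
$$b_n\ge\tfrac12\mu^{n-3}(4n)^{-k_0},$$
and (3.3) gives the bound on $b_n$. The bound on $p_n$ follows from the classical inequality
$$p_{2n+2}\ge\frac{b_n^2}{4(2n+1)n(n+1)^3}\qquad(n\ge1);$$
see [DGHM, Lemma 1.6]. ∎

## 4. Tools for the recursion

From now on fix integers $L\ge1$ and $K\ge2$, and put
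$$R=KL,\qquad \ell=\ell(R),\qquad X=3\ell^2F(L).$$

Say that an infinite bridge $\alpha$ *flanks* a finite bridge $m$ if $D(\alpha,m)=h(m)$ and $\alpha$ has a renewal level in $[h(m),R]$. The bridges flanked by a given $\alpha$ have height at most $R$, and they form a prefix-closed set. Put
$$D_R=\min\big(D,\ \alpha^-(R),\ \beta^-(R)\big).$$
Then $\{D_R\ge r\}\in\mathcal F_r$, and $D_R$ is unchanged by $(\alpha,\beta)\mapsto(\bar\beta,\bar\alpha)$. Moreover,
$$\text{for }m\le\beta,\qquad \alpha\text{ flanks }m\iff h(m)\le D_R. \tag{4.1}$$

### 4.1 Zigzags are rare

Let $f(m)$ be the probability that $\alpha$ flanks $m$ and has a renewal level $s$ with $L<s<h(m)$.

**Lemma 7.** $\displaystyle\sum_m w(m)f(m)f(m^*)\le 4K/N(L)$.

*Proof.* The event defining $f(m)$ depends only on the shortest prefix $a$ of $\alpha$ with $h(a)\ge h(m)$. So the sum is the total weight of the triples $(a,m,a')$ in which $a$ is such a prefix realising the event for $m$, and $a'$ is one for $m^*$.

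*Construction.* Put $h=h(m)>L$, and let $m$ run from $(0,0)$ to $(x,h)$. Root $a$ at $(-1,0)$. Rotate $a'$ through $\pi$ and root it at $(x+1,h)$, so that it runs downwards.

The curve $a$ lies above level $0$, and the rotated $a'$ lies below level $h$. Between these levels, $a$ is strictly to the left of $m$ and the rotated $a'$ is strictly to the right. So the three curves are disjoint.

Remove the four half-edges at the roots of $a,a'$ and at the ends of $m$. Travel up the rotated $a'$, take one step left, travel down $m$, take one step left, and travel up $a$. After translation this is a bridge $\zeta$ of weight $w(a)w(m)w(a')$ and height greater than $L$. We call its three portions the first, middle and last *parts*, and the two added steps the *cut edges*.

The bridge $\zeta$ is irreducible. In the coordinates above, every level in $(0,h)$ is crossed by all three parts. Every level in $[h,h(a))$ is crossed more than once by $a$, by the minimality of $a$. The same argument applies to $a'$ and the levels in $(h-h(a'),0]$.

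The irreducible bridges of height greater than $L$ have total weight $\mathbb P(H>L)\le1/N(L)$. It therefore suffices to show that each $\zeta$ arises from at most $4K$ triples.

*Multiplicity.* Root $\zeta$ at level $0$. For a triple producing $\zeta$, let $B<T$ be the levels bounding the middle part. This part starts in row $T$ and ends in row $B+1$. We have $0\le B=h(a')-h(m)<R$, and the following hold.

(i) The first and middle parts lie below level $T$. The middle and last parts lie above level $B$.

(ii) The last part crosses some level $s\in(B+L,T)$ exactly once. The first part crosses some level $s'\in(B,T-L)$ exactly once.

Compare two triples producing $\zeta$, using subscripts $1$ and $2$. If their middle parts share a vertex, then (i), applied to the endpoints of the middle parts, gives $T_1=T_2$ and $B_1=B_2$.

Otherwise, say that middle part $1$ precedes middle part $2$. By (i), $T_2\ge T_1>s_1$. So middle part $2$ starts above level $s_1$, and by (ii) it stays above that level. Hence $B_2\ge s_1>B_1+L$. It follows that at most $K$ pairs $(B,T)$ occur.

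Now fix $(B,T)$. List the visits of $\zeta$ to row $B+1$ that come after its first visit to row $T$. By (ii), none of them belongs to the first part. The list therefore consists of the first-row vertices of $m$, followed by the first-row vertices of $a$. By the definition of an ordered first row, one of these two groups is a single vertex. So the lower cut edge joins either the first two or the last two vertices in the list.

Symmetrically, there are at most two choices for the upper cut edge. The cut edges determine the triple, so there are at most $4K$ triples. ∎

### 4.2 An overlap inequality

The next lemma produces bridges that have one prescribed property when read forwards and another when read backwards. It is a second-moment relative of the splitting argument behind the Sparre Andersen theorem. For a set $G$ of bridges, write $G^*=\{v^*:v\in G\}$.

**Lemma 8.** *Let $G,G'$ be sets of bridges, let $y\ge1$ be an integer, and let $\delta\ge0$. Let $V$ be the set of bridges of height at most $y$ with at most $\delta$ prefixes outside $G$. Define $V'$ from $G'$ in the same way. Then*
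$$w(V)\,w(V')\le N(2y)\,\Big(1+4\delta+2\,w\big(G\cap (G')^*\big)\Big).$$

*Proof.* Let $\nu(m)$ be the number of factorisations $m=u^*v$ with $u\in V'$ and $v\in V$. Then
$$\sum_mw(m)\nu(m)=w(V)w(V')=:M.$$
Two distinct factorisations of the same bridge have the form
$$m=u^*\cdot(cv)=(c^*u)^*\cdot v,$$
where $c$ is nonempty, $u$ and $c^*u$ lie in $V'$, and $v$ and $cv$ lie in $V$.

For a fixed first factorisation, at most $\delta$ choices of the second have $c\notin G$, because $c$ is a prefix of $cv\in V$. Likewise, for a fixed second factorisation, at most $\delta$ choices of the first have $c^*\notin G'$. The remaining triples $(u,c,v)$ have total weight at most $M\,w(G\cap(G')^*)$. Thus
$$\sum_mw(m)\binom{\nu(m)}2\le M\Big(2\delta+w\big(G\cap(G')^*\big)\Big).$$
The function $\nu$ is supported on bridges of height at most $2y$. So Cauchy–Schwarz gives $M^2\le N(2y)\sum_mw(m)\nu(m)^2$. Now use $\nu^2=\nu+2\binom\nu2$. ∎

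### 4.3 Seeds

We will condition on the two bridges up to a little beyond level $L$. Define
$$t_1=\min\{r\in\mathcal R(\beta):r>L\},\quad t_2=\min\{r\in\mathcal R(\alpha):r>t_1\},\quad t_3=\min\{r\in\mathcal R(\beta):r>t_2\}.$$
If $t_2\le D$ and $t_3\le R$, the *seed* of $(\alpha,\beta)$ is the pair $(a,b)$ of prefixes $a\le\alpha$, $b\le\beta$ with $h(a)=t_2$ and $h(b)=t_3$. Otherwise there is no seed. Let $\Omega_0$ be the set of all possible seeds. If $(a,b)\in\Omega_0$, then every pair of infinite bridges extending $(a,b)$ has seed $(a,b)$.

For $\omega=(a,b)$ write $\bar\omega=(\bar b,\bar a)$. For a set $\Omega$ of pairs write $\bar\Omega=\{\bar\omega:\omega\in\Omega\}$. Call $\Omega$ *admissible* if it has the following three properties.

- **(A1)** For each bridge $m$, the events $\{a\le\alpha\}$, indexed by the pairs $(a,b)\in\Omega$ with $b\le m$, are disjoint.
- **(A2)** For each $(a,b)\in\Omega$, the bridge $a$ has a renewal level in $(L,h(b))$.
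- **(A3)** $\displaystyle\sum_c w(c)\,\mathbb P\big(\exists\,(a,b)\in\Omega:\ a\le\alpha,\ c<b\big)\le X$, where $c$ ranges over all bridges.

Subsets of admissible sets are admissible.

**Lemma 9.** *The sets $\Omega_0$ and $\bar\Omega_0$ are admissible. Moreover,*
$$\mathbb E\,\#\{r\in\mathcal R(\beta):r<t_3,\ r\le\min(D,R)\}\le X,\qquad w(\Omega_0)\le\frac{2F(L)}{N(L)}. \tag{4.2}$$

*Proof.* Property (A1) holds for both sets because a pair of infinite bridges has at most one seed. Property (A2) is witnessed by $t_2$ for $\Omega_0$, and by $t_1$ for $\bar\Omega_0$.

Put $J=[0,\min(D,R)]$, and consider the adapted sets
$$\mathcal S_1=\mathcal R(\beta)\cap J\cap[0,t_1),\quad \mathcal S_2=\mathcal R(\alpha)\cap J\cap[0,t_2),\quad \mathcal S_3=\mathcal R(\beta)\cap J\cap[0,t_3).$$
We have $\mathbb E|\mathcal S_1|=F(L)$. Each $r\in\mathcal S_2\setminus\{t_1\}$ satisfies $r<t_1$, and so $\beta^-(r)\in\mathcal S_1$. Similarly, each $r\in\mathcal S_3\setminus\{t_2\}$ has $\alpha^-(r)\in\mathcal S_2$. By Lemma 4,
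$$\mathbb E|\mathcal S_2|\le\ell F(L)+1\le X,\qquad \mathbb E|\mathcal S_3|\le\ell\big(\ell F(L)+1\big)+1\le X.$$
This gives the first bound in (4.2).

Suppose that $(a,b)\in\Omega_0$, $a\le\alpha$ and $c<b$. If $\beta$ extends $b$, then $h(c)\le t_2\le\min(D,R)$, so $h(c)\in\mathcal S_3$. Since $\mathcal S_3$ is adapted, $h(c)\in\mathcal S_3$ for every $\beta$ extending $c$. Hence the sum in (A3) for $\Omega_0$ is at most $\mathbb E|\mathcal S_3|$. In the same way, the sum for $\bar\Omega_0$ is at most $\mathbb E|\mathcal S_2|$.

Finally, $w(\Omega_0)\le\mathbb P(D\ge L)$. Condition on $\alpha$, and consider the prefix-closed set
$$V=\{c:\ h(c)\le L,\ D(\alpha,c)=h(c)\}.$$
If $D\ge L$, then all prefixes of $\beta$ of height at most $L$ lie in $V$. Since $\mathbb E\,w(V)=F(L)$, Lemma 3(d) applied to $\beta$ gives the second bound. ∎

### 4.4 Stability under appending a reversed seed

We will need to know that, for all but a few prefixes of $\beta$ flanked by $\alpha$, one can append the reversed leg of a random seed and keep the result flanked. The next lemma gives this for an arbitrary prefix-closed property.

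**Lemma 10.** *Let $\Omega$ be admissible, with $q=w(\Omega)>0$. Let $\mathcal A$ be a prefix-closed set of bridges, and put*
$$\theta(u)=\frac1q\sum_{(a,b)\in\Omega}w(a)w(b)\,\mathbf 1\{u\in\mathcal A,\ ub^*\notin\mathcal A\}.$$
*For any bridge $u_0$, the random variable $\Sigma=\sum_{v\le\beta}\theta(u_0v)$ satisfies*
$$\mathbb P\big(\Sigma>2\ell X/q\big)\le\frac1{R+1}.$$

*Proof.* We first show that, for every bridge $u$,
$$\sum_vw(v)\,\theta(uv)\le X/q. \tag{4.3}$$
The sum vanishes if $u\notin\mathcal A$, so let $u\in\mathcal A$. Let $\mathcal E$ be the set of bridges $x$ such that $ux\notin\mathcal A$, but $ux'\in\mathcal A$ for all $x'<x$. An infinite bridge has at most one prefix in $\mathcal E$, so $w(\mathcal E)\le1$.

Multiplied by $q$, the left side of (4.3) is the total weight of the triples $(v,a,b)$ with $(a,b)\in\Omega$, $uv\in\mathcal A$ and $uvb^*\notin\mathcal A$. For such a triple there is a unique factorisation
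$$vb^*=xc^*\qquad\text{with }x\in\mathcal E,$$
and it has $v<x$. Reversal gives $bv^*=cx^*$, so that $c<b\le cx^*$. Also $w(v)w(b)=w(x)w(c)$, and $(x,c,b)$ determines $v$. The total weight is therefore at most
$$\sum_{x\in\mathcal E}w(x)\sum_cw(c)\sum_{(a,b)\in\Omega:\ c<b\le cx^*}w(a).$$
By (A1) with $m=cx^*$, the innermost sum is at most the probability appearing in (A3). This proves (4.3).

We finish with Khas'minskii's moment argument [Kh]. Applying (4.3) $k$ times gives
$$\mathbb E\,\Sigma^k\le k!\sum_{v_1\le\dots\le v_k}w(v_k)\prod_{i=1}^k\theta(u_0v_i)\le k!\,(X/q)^k.$$
Hence $\mathbb E\exp\big(q\Sigma/(2X)\big)\le2$. The probability in the statement is thus at most $2e^{-\ell}\le1/(R+1)$. ∎

## 5. Proof of Proposition 5

Fix an integer $y\ge1$. For $\omega=(a,b)\in\Omega_0$, let $\mathbb E_\omega$ denote expectation given that the seed is $\omega$. Under this conditioning $\alpha=a\alpha_1$ and $\beta=b\beta_1$, where $\alpha_1,\beta_1$ are independent infinite bridges with the original law. Put
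$$Y=\#\{v\le\beta_1:\ y\le h(v)<2y,\ h(bv)\le D_R\},\qquad \phi_y(\omega)=\mathbb E_\omega Y.$$
By Lemma 3(a),
$$Y\le R+1,\qquad\phi_y(\omega)\le N(R)\le KN(L),\qquad\mathbb E_\omega Y^2\le2N(R)^2. \tag{5.1}$$

**Lemma 11.** *For $N(L)\le\lambda\le N(R)$,*
$$\lambda\cdot w\{\omega\in\Omega_0:\phi_y(\omega)>\lambda\}\le2^{21}(\ell X+K^4).$$

*Proof.* Let $\Omega=\{\omega\in\Omega_0:\phi_y(\omega)>\lambda\}$ and $q=w(\Omega)\le1$. Both $\Omega$ and $\bar\Omega$ are admissible. We may assume that
$$\lambda q\ge2^{18}\ell X. \tag{5.2}$$
In particular $\lambda\ge2^{18}$. Let $\pi$ be the probability measure $w/q$ on $\Omega$, and put
$$\Delta=\lambda/512,\qquad\eta=2^{-15}K^{-3}.$$

For any two pairs of bridges $\omega=(a,b)$ and $\omega'=(a',b')$, define
$$\begin{aligned}
G(\omega,\omega')&=\{v:\ \mathbb P(a\alpha_1\text{ flanks }b\,v\,(b')^*)\ge\eta\},\\
V(\omega,\omega')&=\{v:\ h(v)\le2y,\ \text{at most $2\Delta$ prefixes of $v$ lie outside }G(\omega,\omega')\},\\
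W(\omega,\omega')&=w\big(G(\omega,\omega')\cap G(\omega',\omega)^*\big).
\end{aligned}$$
The probability in the first line is over $\alpha_1$. So these objects depend only on the pairs $\omega,\omega'$. The set $V(\omega,\omega')$ is prefix-closed.

**Step 1: the sets $V$ are large.** We show that for each $\omega\in\Omega$, the inequality
$$w\big(V(\omega,\omega')\big)\;w\big(V(\bar\omega,\bar\omega')\big)\ge\lambda N(y)/4 \tag{5.3}$$
holds with $\pi$-probability at least $15/16$ over $\omega'$.

Fix $\omega=(a,b)\in\Omega$, condition on the seed being $\omega$, and write $\phi=\phi_y(\omega)>\lambda$. For a given $\omega'=(a',b')$, call a prefix $v$ of $\beta_1$

- *alive* if $\alpha$ flanks $bv$;
- *fragile* if it is alive but $\alpha$ does not flank $bv(b')^*$;
- *lucky* if $\alpha$ flanks $bv(b')^*$ although $v\notin G(\omega,\omega')$.

Every alive prefix outside $G(\omega,\omega')$ is fragile or lucky. Make the same definitions for prefixes of $\bar\alpha_1$, replacing $(\alpha,\beta,\omega,\omega')$ by $(\bar\beta,\bar\alpha,\bar\omega,\bar\omega')$.

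Let $E_{\rm f}$ be the event that $\beta_1$ and $\bar\alpha_1$ together have more than $\Delta$ fragile prefixes. Let $E_{\rm l}$ be the event that together they have more than $\Delta$ lucky prefixes. We bound the contributions to $\phi=\mathbb E_\omega Y$ of these two events and of the complement of their union.

*Fragile prefixes.* For fixed $\alpha,\beta$, average the numbers of fragile prefixes of $\beta_1$ and $\bar\alpha_1$ over $\omega'\sim\pi$. Call these averages $\Sigma_1$ and $\Sigma_2$.

Conditionally on $\alpha$, Lemma 10 applies to $\Sigma_1$, with $u_0=b$ and with $\mathcal A$ the set of bridges flanked by $\alpha$. Conditionally on $\beta$, it applies to $\Sigma_2$, with the family $\bar\Omega$, with $u_0=\bar a$ and with $\mathcal A$ the set of bridges flanked by $\bar\beta$.

Markov's inequality in $\omega'$, followed by Lemma 10, (5.1) and (5.2), gives
$$\sum_{\omega'}\pi(\omega')\,\mathbb E_\omega[Y\mathbf 1_{E_{\rm f}}]\le\mathbb E_\omega\Big[Y\min\Big(1,\frac{\Sigma_1+\Sigma_2}\Delta\Big)\Big]\le\frac{4\ell X}{q\Delta}\,\phi+2\le\frac\phi{128}+2\le\frac\phi{64}.$$
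So, with $\pi$-probability at least $15/16$,
$$\mathbb E_\omega[Y\mathbf 1_{E_{\rm f}}]\le\phi/4. \tag{5.4}$$

*Lucky prefixes.* Fix $\omega'$. A lucky prefix has height at most $R$. By independence and the definition of $G$, a given bridge $v$ is a lucky prefix of $\beta_1$ with probability at most $\eta\,w(v)$. The same holds for $\bar\alpha_1$.

Since $N(R)\le K\lambda$, the event $E_{\rm l}$ has probability at most $2\eta N(R)/\Delta\le2^{10}\eta K$. Cauchy–Schwarz and (5.1) give
$$\mathbb E_\omega[Y\mathbf 1_{E_{\rm l}}]\le\big(2K^2\lambda^2\cdot2^{10}\eta K\big)^{1/2}=\lambda/4. \tag{5.5}$$

*The remaining contribution.* Suppose that neither event occurs, and that $v$ is counted by $Y$. By (4.1), all prefixes of $v$ are alive. At most $2\Delta$ of them are fragile or lucky, so $v\in V(\omega,\omega')$.

Now let $u\le\bar\alpha_1$ have height at most $y$. Since $h(a)<h(b)$,
$$h(\bar au)\le h(b)+y\le h(bv)\le D_R.$$
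So $u$ and all its prefixes are alive, and $u\in V(\bar\omega,\bar\omega')$.

The bridges $\alpha_1$ and $\beta_1$ are independent. Lemma 3(d), applied to $\bar\alpha_1$, therefore gives
$$\mathbb E_\omega\big[Y\mathbf 1_{(E_{\rm f}\cup E_{\rm l})^c}\big]\le w\big(V(\omega,\omega')\big)\cdot\frac{2\,w\big(V(\bar\omega,\bar\omega')\big)}{N(y)}.$$
When (5.4) holds, (5.5) shows that the left side is at least $3\phi/4-\lambda/4\ge\lambda/2$. This proves (5.3).

**Step 2: the overlaps $W$ are small.** Let $v\in G(\omega,\omega')\cap G(\omega',\omega)^*$, and put $m=bv(b')^*$. Then $m^*=b'v^*b^*$, so
$$\mathbb P(a\alpha_1\text{ flanks }m)\ge\eta,\qquad\mathbb P(a'\alpha_1\text{ flanks }m^*)\ge\eta.$$
Also $w(m)=w(b)w(v)w(b')$, and $(m,\omega,\omega')$ determines $v$. Hence
$$\eta^2\sum_{\omega,\omega'\in\Omega}w(\omega)w(\omega')W(\omega,\omega')\le\sum_mw(m)\,g(m)\,g(m^*),$$
where
$$g(m)=\sum_{(a,b)\in\Omega:\ b\le m}w(a)\,\mathbb P(a\alpha_1\text{ flanks }m).$$

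Each summand in $g(m)$ is the unconditioned probability that $a\le\alpha$ and $\alpha$ flanks $m$. These events are disjoint by (A1). By (A2), they are contained in the event defining $f(m)$. So $g\le f$, and Lemma 7 applies. The same argument works for $\bar\Omega$.

Now let $\omega,\omega'$ be independent with law $\pi$. We have shown that $W(\omega,\omega')+W(\bar\omega,\bar\omega')$ has mean at most $8K/(\eta^2q^2N(L))$. So, with probability at least $3/4$,
$$W(\omega,\omega')+W(\bar\omega,\bar\omega')\le W_0:=\frac{32K}{\eta^2q^2N(L)}. \tag{5.6}$$

**Step 3: comparison.** By Steps 1 and 2, there are $\omega,\omega'\in\Omega$ such that (5.6) holds, and (5.3) holds for both $(\omega,\omega')$ and $(\omega',\omega)$. Multiply these two instances of (5.3) and regroup:
$$\Big(\frac{\lambda N(y)}4\Big)^2\le\Big[w\big(V(\omega,\omega')\big)\,w\big(V(\omega',\omega)\big)\Big]\cdot\Big[w\big(V(\bar\omega,\bar\omega')\big)\,w\big(V(\bar\omega',\bar\omega)\big)\Big].$$
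Apply Lemma 8 with height bound $2y$ and $\delta=2\Delta$. Each bracket is at most $N(4y)(1+8\Delta+2W_0)$. Since $N(4y)\le4N(y)$, we get
$$\lambda\le16(1+8\Delta+2W_0)=16+\lambda/4+32W_0.$$
As $\lambda\ge64$, it follows that
$$\lambda\le64W_0=\frac{2^{41}K^7}{q^2N(L)}.$$
Multiplying by $\lambda q^2$ and using $\lambda\le KN(L)$ gives $(\lambda q)^2\le2^{41}K^8$. Hence $\lambda q\le2^{21}K^4$. ∎

*Proof of Proposition 5.* By (4.2), (5.1) and Lemma 11, for every $y\ge1$,
$$\begin{aligned}
\sum_{\omega\in\Omega_0}w(\omega)\phi_y(\omega)&\le N(L)\,w(\Omega_0)+2^{21}(\ell X+K^4)\int_{N(L)}^{N(R)}\frac{d\lambda}\lambda\\
&\le2F(L)+2^{21}\ell\,(\ell X+K^4)\\
&\le C\ell^4\big(F(L)+K^4\big).
\end{aligned}$$

We now count the renewal levels of $\beta$ in $[0,D_R]$. By (4.2), those that are at most $t_3$ contribute at most $X+1$ in expectation.

If such a level exceeds $t_3$, then there is a seed $(a,b)$. The level equals $h(bv)$ for a nonempty prefix $v\le\beta_1$. It is counted by $Y$ for exactly one $y\in\{1,2,4,\dots\}$ with $y\le R$. There are at most $2\ell$ such values of $y$. Hence
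$$\mathbb E\,\big|\mathcal R(\beta)\cap[0,D_R]\big|\le C\ell^5\big(F(L)+K^4\big).$$

By symmetry, the same bound holds for the adapted set $\mathcal S=\mathcal R(\alpha)\cap[0,D_R]$. If $r\in\mathcal R(\beta)$ and $r\le\min(D,R)$, then $\alpha^-(r)$ is at most each of $D$, $\alpha^-(R)$ and $\beta^-(R)$. So $\alpha^-(r)\in\mathcal S$. Lemma 4 now gives
$$F(R)\le\ell\,\mathbb E|\mathcal S|\le C\ell^6\big(F(L)+K^4\big).$$
This proves Proposition 5, and completes the proofs of Theorems 1 and 2. ∎
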